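\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{metatheorem}[theorem]{Meta-Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\hel}{\mathfrak h}
\newcommand{\ud}{\mathrm d}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[MFGs with local couplings and transport common noise]{Mean field games with local couplings\\ and transport common noise}
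\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a common noise restores uniqueness in quadratic second order mean field games with local couplings on the torus of dimension at most three. The running cost is a bounded function of the pointwise value of the density. It need not be monotone, regularizing or small, and the horizon is arbitrary. The noise is a Gaussian velocity field of arbitrarily small intensity, and finitely many Fourier modes suffice. The equilibrium is adapted to the noise, and the master equation has a unique solution that is Lipschitz for the Hellinger distance. As the noise vanishes, the equilibrium selects the global minimizers of the associated nonconvex control problem. The proof rests on an a priori estimate in which a change of measure gains one spatial derivative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

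The object of this paper is the following equation. Its unknown $U(t,x,\mu)$ depends on a time $t\in[0,T]$, a point $x$ of the torus $\T^d$, $d\le3$, and a probability density $\mu$:
\begin{equation}\label{master}
\begin{split}
&\partial_tU+\nu\Delta_xU-\tfrac12|\nabla_xU|^2+f\bigl(x,\mu(x)\bigr)\\
&\quad+\int\bigl[\nu\dv_yD_\mu U(y)-\nabla_xU(t,y,\mu)\cdot D_\mu U(y)\bigr]\mu(\ud y)\\
&\quad+\int\mathcal Q(x-y)\dv_xD_\mu U(y)\,\mu(\ud y)
+\frac12\iint\mathcal Q(y-y')\operatorname{tr}D^2_{\mu\mu}U(y,y')\,\mu(\ud y)\mu(\ud y')=0,\\
&U(T,x,\mu)=g(x).
\end{split}
\end{equation}
Here $D_\mu$ is the intrinsic derivative of \cite{CDLL}, $\mathcal Q$ is a covariance function, and $\nu=1+\mathcal Q(0)/2$. For $\mathcal Q=0$, this is the master equation of the mean field game (MFG) system of Lasry and Lions \cite{LL},
\begin{equation}\label{LL}
-\partial_tu-\Delta u+\tfrac12|\nabla u|^2=f\bigl(x,m(t,x)\bigr),\qquad
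\partial_tm-\Delta m-\dv(m\nabla u)=0,
\end{equation}
with $u(T)=g$ and $m(0)=\mu$. The coupling is \emph{local}: a player reacts to the density at her own position. When $f$ decreases in $m$, the players tend to aggregate, and \eqref{LL} may have a continuum of solutions. The third line of \eqref{master} comes from a common noise. All players are carried by the same Gaussian velocity field, which is white in time and has spatial covariance $\mathcal Q$.

We prove that this noise restores uniqueness, however weak it is, provided it excites enough Fourier modes. The game has exactly one equilibrium, and this equilibrium is a function of the noise (Theorem \ref{th:mfg}). The master equation has a unique Lipschitz solution on any horizon (Theorem \ref{th:master}). In the zero-noise limit, the equilibrium concentrates on the global minimizers of the energy whose critical points solve \eqref{LL} (Theorem \ref{th:select}). Apart from the velocity field, nothing is added to the dynamics or to the costs.

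The difficulty is a lack of derivatives. By Girsanov's theorem, a random velocity field can absorb any drift in its Cameron--Martin space. If that space is the Sobolev space $H^s$, then finite variance requires $s>d/2$. On the other hand, the source $f(x,m)$ is a priori only bounded, so parabolic regularity gives the drift $-\nabla u$ at most one derivative. This is not enough when $d\ge2$. In addition, the noise compresses the population, so the density has no deterministic upper or positive lower bound.

We therefore absorb only the low frequencies of the \emph{difference} between two drifts. Over a time $\tau$, a Girsanov density departs from $1$ by an amount of order $\sqrt\tau$, which is worth one spatial derivative in parabolic scaling. Hence the effect of the change of measure on $\nabla u$ can be estimated in $H^s$ for $s<2$, uniformly in the frequency cutoff. The high frequencies are handled by the idiosyncratic noise, through an inequality for the Hellinger distance that is insensitive to the common noise. The outcome is Theorem \ref{th:apriori}, the main estimate of the paper. The restriction $d\le3$ comes from the two conditions $d/2<s<2$.

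We now place these results in context. MFGs go back to \cite{LL,HMC}. For local couplings, uniqueness is known under monotonicity \cite{LL}, under a small violation of it \cite{CP}, and in short time; see \cite{AM} for the master equation in the last regime. It fails in general \cite{CT,Ci}; see also \cite{BF}. Restoration of uniqueness by a common noise was proved for linear-quadratic games in \cite{FT}. It was proved for finite state games by Bayraktar, Cecchin, Cohen and Delarue \cite{BCCD}, whose work is our starting point. They use a Wright--Fisher noise together with a drift that repels the population from the boundary of the simplex. On a continuous state space, Delarue \cite{De} uses an infinite-dimensional Ornstein--Uhlenbeck forcing, which alters the mean field structure. Delarue and Ouknine \cite{DO} preserve that structure for first order games in dimension one. Both works require costs that are Lipschitz for a Wasserstein distance, which excludes local couplings. We know of no earlier restoration result for local couplings, in any dimension.

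Selection by vanishing common noise was obtained for a linear-quadratic game in \cite{DFT} and for finite state potential games in \cite{CD}. From \cite{CD} we take the plan of identifying the noisy equilibrium with the optimizer of a control problem. Selection by finite-player games is a different question, recently treated in \cite{DJS}.

Several tools are borrowed. Girsanov's theorem is used to solve forward-backward equations in \cite{DG}, and to regularize McKean--Vlasov equations by a common noise in \cite{Ma,CJ}. Coupling by change of measure goes back to \cite{ATW}. Its restriction to low modes is familiar from the ergodic theory of the Navier--Stokes equations \cite{EMS}. The noise is of the type introduced by Kraichnan \cite{Kr}, and its closed equation for the energy spectrum is used to estimate negative Sobolev norms in \cite{GGM}. Our bound on $\nabla u$ adapts the coupling by reflection of \cite{LR,PP}.

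The paper is laid out as follows. Section \ref{s:model} describes the game and gives informal statements. Section \ref{s:statements} gives a meaning to \eqref{master}, states the results in full, and proves the facts needed about the forward equation. Section \ref{s:proofs} deduces the three theorems from two a priori estimates, which are proved in Section \ref{s:apriori}.

\medskip
\noindent\textbf{Notation.}
The torus $\T^d=(\R/2\pi\mathbb Z)^d$, $d\in\{1,2,3\}$, carries the normalized Lebesgue measure, and $(\cdot,\cdot)$ is the corresponding pairing. We put $\langle k\rangle=(1+|k|^2)^{1/2}$ and $\|h\|_b^2=\sum_k\langle k\rangle^{2b}|\hat h(k)|^2$, so that $\|\cdot\|_0$ is the $L^2$ norm. The set of probability densities in $L^2$ is $\cP$. The Hellinger distance is
\[
\hel(\mu,\mu')=\|\sqrt\mu-\sqrt{\mu'}\|_0 ,
\]
with its usual extension to probability measures. We fix once and for all
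\[
s\in(3/2,2),\qquad a=s/2\in(3/4,1).
\]
We use that $H^{3/4}\subset L^4$, that $H^s\subset L^\infty$, and that multiplication maps $H^s\times H^b$ continuously into $H^b$ for $|b|\le s$. Conditional expectation given $\cF_t$ is written $\E_t$. Unless stated otherwise, constants $C$ depend only on $d,s,T$ and on the constant $M$ in \eqref{A} below.

\section{Model and first versions of the main results}\label{s:model}

\subsection{The game without common noise}
A player chooses a drift $\beta$ and moves according to $\ud X_t=\beta_t(X_t)\ud t+\sqrt2\,\ud B_t$. Given the flow $(m_t)$ of densities of the population, she pays $\frac12|\beta_t|^2+F(m_t)$ per unit of time and $G(m_T)$ at time $T$, all evaluated at her position. The system \eqref{LL} corresponds to $F(\mu)(x)=f(x,\mu(x))$ and $G(\mu)=g$.

The game is called \emph{potential} if there are functions $\mathsf F,\mathsf G:\cP\to\R$ such that
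\begin{equation}\label{pot}
\mathsf F(\mu')-\mathsf F(\mu)=\int_0^1\bigl(F(\mu+\eta(\mu'-\mu)),\mu'-\mu\bigr)\ud\eta ,
\end{equation}
and likewise for $\mathsf G$ and $G$. The game behind \eqref{LL} is always potential, with $\mathsf F(\mu)=\int\int_0^{\mu(x)}f(x,z)\ud z\,\ud x$ and $\mathsf G(\mu)=(g,\mu)$. The associated energy is
\begin{equation}\label{energy}
\mathcal J^0(\beta)=\mathsf G(q_T)+\int_0^T\Bigl[\mathsf F(q_t)+\tfrac12(|\beta_t|^2,q_t)\Bigr]\ud t,
\qquad \partial_tq=\Delta q-\dv(\beta q),\quad q_0=\mu .
\end{equation}
Its first order optimality condition is \eqref{LL}; see \cite{LL}.

\begin{example}\label{ex}
The following is a variant of \cite[Section 4]{CT}. Take $f(x,z)=-A\arctan z$, $g=0$ and $\mu=1$. Then $m\equiv1$ is an equilibrium. For $q=1+\delta t\cos x_1$ and $\beta=-\delta(1+t)\sin x_1/q$,
\[
\mathcal J^0(\beta)-\mathcal J^0(0)=\frac{\delta^2}8\int_0^T\bigl[2(1+t)^2-At^2\bigr]\ud t+o(\delta^2).
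\]
So for large $A$ the minimizing flows are not constant, and their translates form a continuum of equilibria.
\end{example}

\subsection{Stochastic Fokker--Planck equation}
Let $(e_k)_{k\in\mathbb Z^d}$ be the real Fourier basis: $e_0=1$, and each pair $\pm k\neq0$ labels the functions $\sqrt2\cos(k\cdot x)$ and $\sqrt2\sin(k\cdot x)$. For an intensity $\varepsilon\in(0,1]$ and a cutoff $N\in\mathbb N\cup\{\infty\}$, set
\[
\sigma_k=\varepsilon\langle k\rangle^{-s}\mathbf 1_{\{|k|\le N\}}\,e_k,\qquad
\mathcal Q(x-y)=\sum_k\sigma_k(x)\sigma_k(y),\qquad 2\kappa=\mathcal Q(0),\qquad \nu=1+\kappa .
\]
Thus $\sum_k\sigma_k^2\equiv2\kappa\le C\varepsilon^2$.

A \emph{setup} is a filtered probability space, satisfying the usual conditions, with independent $d$-dimensional $(\cF_t)$-Brownian motions $W=(W^k)_{k\in\mathbb Z^d}$. The filtration may be larger than that of $W$. A \emph{strategy} is a bounded progressively measurable random vector field $\beta_t(x)$. A player now moves according to
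\begin{equation}\label{particle}
\ud X_r=\beta_r(X_r)\ud r+\sqrt2\,\ud B_r+\sum_k\sigma_k(X_r)\ud W^k_r ,
\end{equation}
where $B$ is independent of the setup. As in \cite{BCCD}, we formulate the game through the equation for her conditional law,
\begin{equation}\label{FP}
\ud q_r=\bigl[\nu\Delta q_r-\dv(\beta_rq_r)\bigr]\ud r-\sum_k\nabla(\sigma_kq_r)\cdot\ud W_r^k .
\end{equation}
A solution on $[t,T]$ is an adapted process with paths in $C([t,T];H^{-1})\cap L^2(t,T;L^2)$ that satisfies \eqref{FP} in $H^{-2}$. The next three propositions are proved in Subsection \ref{ss:aux}.

\begin{proposition}\label{p:FP}
For every strategy $\beta$ and every $\cF_t$-measurable $h\in H^{-1}$, equation \eqref{FP} has a unique solution $q_r=\Phi^\beta_{t,r}h$ with $q_t=h$. If $h\in\cP$, then $q$ is a flow of probability measures, $q_r\in\cP$ a.s.\ for each $r$, and
\begin{equation}\label{L2}
\E_t\|q_r\|_0^2\le C(r-t)^{-s}.
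\end{equation}
Here $C$ also depends on $\|\beta\|_\infty$, but not on $h$, $\varepsilon$ or $N$.
\end{proposition}

We will combine \eqref{L2} with Khasminskii's lemma, which reads as follows. Let $I$ be the time integral of a nonnegative progressive process. If $\E_\rho[I_r-I_\rho]\le1/2$ for all $\rho\in[t,r]$, then $\E_t\exp(I_r-I_t)\le2$.

\begin{proposition}\label{p:hel}
Let $q=\Phi^\beta_{t,\cdot}\mu$ and $q'=\Phi^{\beta'}_{t,\cdot}\mu'$, with $\mu,\mu'\in\cP$. Almost surely, for all $r\in[t,T]$,
\begin{equation}\label{hel}
\begin{split}
\hel^2(q_r,q'_r)-\hel^2(\mu,\mu')&\le\frac18\int_t^r\bigl(|\beta_\rho-\beta'_\rho|^2,\sqrt{q_\rho q'_\rho}\bigr)\ud\rho\\
&\le\int_t^r\|\beta_\rho-\beta_\rho'\|_{L^4}^2\bigl(\|q_\rho\|_0+\|q'_\rho\|_0\bigr)\ud\rho .
\end{split}
\end{equation}
\end{proposition}

\begin{proposition}\label{p:closed}
Let $\mathsf b:[0,T]\times\cP\to L^4(\T^d;\R^d)$ be Borel and bounded in $L^\infty$, with $\|\mathsf b(r,\mu)-\mathsf b(r,\mu')\|_{L^4}\le L\hel(\mu,\mu')$. For every strategy $\beta$ and every $\cF_t$-measurable $\mu\in\cP$, there is a unique process $m$ such that
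\[
m=\Phi_{t,\cdot}^{\beta+\mathsf b(\cdot,m)}\mu .
\]
If $\beta=0$, then $m$ is a nonanticipative measurable function of $\mu$ and of the increments of $W$ after $t$. This function does not depend on the setup.
\end{proposition}

\subsection{The game with common noise and two meta-statements}
Fix $\mu\in\cP$. In an environment $m$, the cost of a strategy $\beta$ is
\[
J(\beta;m)=\E\Bigl[(G(m_T),q_T)+\int_0^T\bigl(F(m_t)+\tfrac12|\beta_t|^2,q_t\bigr)\ud t\Bigr],\qquad q=\Phi^\beta_{0,\cdot}\mu .
\]

\begin{definition}\label{d:eq}
An \emph{equilibrium} on a given setup is a pair $(m,\alpha)$, where $\alpha$ is a strategy, $m=\Phi^\alpha_{0,\cdot}\mu$, and $J(\alpha;m)\le J(\beta;m)$ for every strategy $\beta$. Two equilibria are identified if their flows are indistinguishable and their strategies agree $m_t(x)\,\ud x\,\ud t\,\ud\PP$-almost everywhere.
\end{definition}

An equilibrium is not required to be adapted to $W$. So the players may coordinate on any further public signal contained in the filtration.

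\begin{metatheorem}
Let $f$ be bounded and sufficiently regular in the density. For every $\varepsilon\in(0,1]$ and every sufficiently large $N$, the game has a unique equilibrium and \eqref{master} has a unique solution.
\end{metatheorem}

\begin{metatheorem}
As $\varepsilon\to0$, this equilibrium approaches the set of flows that minimize \eqref{energy}.
\end{metatheorem}

\section{From the stochastic heat flow to complete statements}\label{s:statements}

\subsection{The stochastic heat flow and its adjoint}
Write $\Phi=\Phi^0$. In mean square, $\Phi$ smooths like the heat semigroup within a limited range of exponents, uniformly in the noise.

\begin{lemma}\label{l:smooth}
Let $1\le b\le s+1$ and $0\le c\le b$. For every $\cF_t$-measurable $h\in H^{-1}$ and every $r>t$,
\[
\E_t\|\Phi_{t,r}h\|_{-c}^2\le C(r-t)^{-(b-c)}\|h\|_{-b}^2 .
\]
\end{lemma}

The proof is in Subsection \ref{ss:aux}. For an $\cF_r$-measurable $\psi$, define the $\cF_t$-measurable function $S_{t,r}\psi$ by $(S_{t,r}\psi,h)=\E_t(\psi,\Phi_{t,r}h)$. For the same exponents, the Cauchy--Schwarz inequality gives
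\begin{equation}\label{S}
\|S_{t,r}\psi\|_b\le C(r-t)^{-(b-c)/2}\bigl(\E_t\|\psi\|_c^2\bigr)^{1/2}.
\end{equation}
Let $g$ be $\cF_T$-measurable and bounded in $H^3$, and let $\psi$ be progressive and bounded in $L^2$. Set
\[
\cI_t[g,\psi]=S_{t,T}g+\int_t^TS_{t,r}\psi_r\,\ud r .
\]
We use the progressive version given by optional projection. Since $a<1$,
\begin{equation}\label{I}
\|\cI_t[g,\psi]\|_{1+a}\le C\bigl(\E_t\|g\|_3^2\bigr)^{1/2}+C\operatorname*{ess\,sup}_{r\in[t,T]}\bigl(\E_t\|\psi_r\|_0^2\bigr)^{1/2}.
\end{equation}

For $q=\Phi^\beta_{t,\cdot}h$, we have Duhamel's formula
\begin{equation}\label{duhamel}
q_r=\Phi_{t,r}h-\int_t^r\Phi_{\rho,r}\dv(\beta_\rho q_\rho)\,\ud\rho .
\end{equation}
Indeed, by the stochastic Fubini theorem, both sides solve the driftless equation with the source $-\dv(\beta q)$. For $u=\cI[g,\psi]$ and $r\in[t,T]$, it follows that
\begin{equation}\label{dual}
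(u_t,h)=\E_t\Bigl[(u_r,q_r)+\int_t^r(\psi_\rho-\beta_\rho\cdot\nabla u_\rho,q_\rho)\ud\rho\Bigr].
\end{equation}
For $r=T$, pair \eqref{duhamel} with $g$ and with $\psi$, and condition on $\cF_\rho$ inside the integral. For general $r$, subtract the identity started at time $r$.

\subsection{Reformulation of the master equation}
From now on we assume that the maps $F:\cP\to L^\infty$ and $G:\cP\to H^3$ satisfy
\begin{equation}\label{A}
\|F(\mu)\|_\infty+\|G(\mu)\|_3\le M,\qquad
\|F(\mu)-F(\mu')\|_0+\|G(\mu)-G(\mu')\|_3\le M\,\hel(\mu,\mu').
\end{equation}
The conditions on $F$ hold, for some $M$, whenever $F(\mu)(x)=f(x,\mu(x))$ with $f$ bounded, measurable in $x$, and Lipschitz in $\sqrt z$ uniformly in $x$. This covers Example \ref{ex}, and every bounded Lipschitz $f$ that is constant in $z$ for large $z$. The assumption also allows couplings without a potential, such as $f(x,\mu(x+x_0))$.

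The equation \eqref{master} is understood along its characteristics, in the spirit of \cite{BLL}.

\begin{definition}\label{d:master}
A \emph{Lipschitz solution} of the master equation is a Borel map $U:[0,T]\times\cP\to H^{1+a}$ with the following properties. It is bounded in $H^{1+a}\cap W^{1,\infty}$. It is $\hel$-Lipschitz with values in $H^{1+a}$, uniformly in time. Finally, for all $(t,\mu)$,
\[
U(t,\mu)=\cI_t\bigl[G(m_T),F(m)-\tfrac12|\nabla U(\cdot,m)|^2\bigr],
\]
where $m$ is the solution, given by Proposition \ref{p:closed}, of
\begin{equation}\label{closed}
m=\Phi_{t,\cdot}^{-\nabla U(\cdot,m)}\mu .
\end{equation}
\end{definition}

\subsection{Complete statements}
Assume \eqref{A}. There is a constant $C=C(d,s,T,M)$ such that the three theorems below hold with
\[
N_0(\varepsilon)=\exp\bigl(C\varepsilon^{-2/(2-s)}\bigr).
\]

\begin{theorem}\label{th:mfg}
Let $\varepsilon\in(0,1]$ and $N_0(\varepsilon)\le N\le\infty$. For every $\mu\in\cP$ and on every setup, the game has exactly one equilibrium. It is adapted to $W$, and its law does not depend on the setup.
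\end{theorem}

\begin{theorem}\label{th:master}
For the same $\varepsilon$ and $N$, the master equation has a unique Lipschitz solution $U$. The equilibrium flow solves \eqref{closed} with $t=0$, and $\alpha_r=-\nabla U(r,m_r)$. Moreover, $\|\nabla U\|_\infty\le R_0$, where $R_0$ does not depend on $\varepsilon$ or $N$.
\end{theorem}

\begin{theorem}\label{th:select}
Assume also that the game is potential, and fix $\mu\in\cP$. Then $\mathcal J^0$ attains its infimum over bounded deterministic drifts. Let $\mathcal M$ be the set of optimal flows. Let $(m^\varepsilon,\alpha^\varepsilon)$ be the equilibrium of Theorem \ref{th:master}, for any choice of $N=N(\varepsilon)\in[N_0(\varepsilon),\infty]$. Then
\[
0\le\E\,\mathcal J^0(\alpha^\varepsilon)-\min\mathcal J^0\le C_\mu\,\varepsilon ,
\]
and the distance from $m^\varepsilon$ to $\mathcal M$ in $L^2((0,T)\times\T^d)$ tends to $0$ in probability as $\varepsilon\to0$.
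\end{theorem}

\begin{remark}
(1) For finite $N$, the noise is smooth and finite-dimensional. For $N=\infty$, a single noise works for all $F$, $G$ and $T$.

(2) In Example \ref{ex} with $A$ large, the equilibrium $m\equiv1$ is not selected, although both the data and the law of the noise are translation invariant.

(3) The proof uses that the Hamiltonian is quadratic, that $F$ is bounded, that $G$ is regularizing, and that $d\le3$. We do not know whether the theorems hold for $d\ge4$.
\end{remark}

\subsection{Proofs of the auxiliary results}\label{ss:aux}

\subsubsection{Energy estimates}
We have $\sum_k\|\nabla(\sigma_kq)\|_{-1}^2\le\sum_k\|\sigma_kq\|_0^2=2\kappa\|q\|_0^2$. Since $\nu=1+\kappa$, in the scalar product of $H^{-1}$ we get
\[
2\langle\nu\Delta q-\dv(\beta q),q\rangle_{-1}+\sum_k\|\nabla(\sigma_kq)\|_{-1}^2\le-\|q\|_0^2+(2\nu+\|\beta\|_\infty^2)\|q\|_{-1}^2 .
\]
So \eqref{FP} is a coercive linear equation in the triple $L^2\subset H^{-1}\subset H^{-2}$. By \cite{KR}, it has a unique solution, and
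\begin{equation}\label{en}
\E_t\Bigl[\sup_{r\in[t,T]}\|q_r\|_{-1}^2+\int_t^T\|q_r\|_0^2\ud r\Bigr]\le C\|h\|_{-1}^2 .
\end{equation}
Let $q'$ solve \eqref{FP} with data $h',\beta'$ and with a truncation of the noise, whose constant is $\kappa'\le\kappa$. The zero noise is allowed. The same estimate, applied to $q-q'$, gives
\begin{equation}\label{stab}
\begin{split}
&\E_t\Bigl[\sup_{\rho\in[t,r]}\|q_\rho-q'_\rho\|_{-1}^2+\int_t^r\|q_\rho-q'_\rho\|_0^2\ud\rho\Bigr]\\
&\qquad\le C\Bigl(\|h-h'\|_{-1}^2+(\kappa-\kappa')\|h'\|_{-1}^2+\E_t\int_t^r\|(\beta_\rho-\beta'_\rho)q'_\rho\|_0^2\ud\rho\Bigr).
\end{split}
\end{equation}
In \eqref{en} and \eqref{stab}, $C$ also depends on the bounds of the drifts.

By \eqref{stab}, every solution is a limit of \emph{regular} solutions, meaning that $N<\infty$ and that $h$ and $\beta$ are smooth in space with bounded derivatives. Regular solutions have finite second moments in every Sobolev space, and they are strictly positive if $h$ is \cite{KR,Ku}.

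\subsubsection{Proof of Lemma \ref{l:smooth}}
By conditioning, approximation and Fatou's lemma, we may assume that $h$ is deterministic and that the solution is regular. Let $y_k(r)=\E|\widehat{\Phi_{t,r}h}(k)|^2$ and $\gamma_k=\varepsilon^2\langle k\rangle^{-2s}\mathbf 1_{\{|k|\le N\}}$, so that $\sum_k\gamma_k=2\kappa$. It\^o's formula gives
\begin{equation}\label{spec}
y_k'=|k|^2\bigl(-2\nu y_k+(\gamma*y)_k\bigr).
\end{equation}

\emph{First Step.} Put $w(k)=L^2+|k|^2$. We claim that, for some $L=L(d,s)\ge1$,
\begin{equation}\label{conv}
\gamma*w^{-p}\le(2\kappa+1)\,w^{-p},\qquad 0\le p\le s .
\end{equation}
Let $\delta\in(0,1)$. If $|j|\le\delta\sqrt{w(k)}$, then $w(k-j)\ge(1-\delta)^2w(k)$. For the other $j$ we have $|j|>\delta L$ and $\gamma_j\le\delta^{-2s}w(k)^{-s}$, and we use $x^p\le1+x^s$ with $x=w(k)/w(k-j)$. Hence
\[
w(k)^p(\gamma*w^{-p})(k)\le2\kappa(1-\delta)^{-2s}+\sum_{|j|>\delta L}\langle j\rangle^{-2s}+\delta^{-2s}\sum_jw(j)^{-s}.
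\]
Since $2s>d$, we obtain \eqref{conv} by taking $\delta$ small and then $L$ large.

Let $Y_b=\sum_kw(k)^{-b}y_k$. For $1\le b\le s+1$, \eqref{spec} and \eqref{conv} give $Y_b'\le-Y_{b-1}+2\nu L^2Y_b$. Therefore, for $t\le\rho<r$,
\begin{equation}\label{Y}
Y_b(r)+\int_\rho^rY_{b-1}\le CY_b(\rho).
\end{equation}

\emph{Second Step.} Choose $\rho'\in(\rho,r)$ with $Y_{b-1}(\rho')\le CY_b(\rho)/(r-\rho)$. For $\max(1,b-1)\le b'\le b$, H\"older's inequality and \eqref{Y} give
\begin{equation}\label{Y2}
Y_{b'}(r)\le CY_{b'}(\rho')\le C(r-\rho)^{b'-b}Y_b(\rho).
\end{equation}
To reach the exponent $0$, let $z_k=\sup_{r\in[\rho,T]}(r-\rho)y_k(r)$. This sequence is summable because the solution is regular. Variation of constants in \eqref{spec} gives
\[
z_k\le\frac{(\gamma*z)_k}{2\nu}+\int_\rho^Ty_k .
\]
Summing over $k$ yields $\sum_kz_k\le\nu\int_\rho^TY_0\le CY_1(\rho)$. Thus $Y_0(r)\le C(r-\rho)^{-1}Y_1(\rho)$.

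Now split $[t,r]$ into three equal parts. Apply \eqref{Y2} on the first two, which suffices to go from $b<3$ to $1$, and apply the last bound on the third. This gives $Y_0(r)\le C(r-t)^{-b}Y_b(t)$. H\"older's inequality between this bound and \eqref{Y} completes the proof.\qed

\subsubsection{Proof of Proposition \ref{p:FP}}
Existence and uniqueness were proved above. Mass is conserved, and nonnegativity follows by approximation. A probability measure has $H^{-s}$ norm at most $C$. By \eqref{duhamel} and Lemma \ref{l:smooth}, the function $n(r)=(\E_t\|q_r\|_0^2)^{1/2}$ satisfies
\[
n(r)\le C(r-t)^{-s/2}+C\|\beta\|_\infty\int_t^r(r-\rho)^{-1/2}n(\rho)\ud\rho .
\]
It is integrable by \eqref{en}. Since $s<2$, the singular Gronwall lemma gives \eqref{L2}.\qed

\subsubsection{Proof of Proposition \ref{p:hel}}
Assume first that $q$ and $q'$ are regular and positive. As $\sum_k\sigma_k^2$ is constant, the Stratonovich form of \eqref{FP} is
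\[
\ud q=[\Delta q-\dv(\beta q)]\ud r-\sum_k\nabla(\sigma_kq)\circ\ud W^k .
\]
The function $\sqrt{qq'}$ is homogeneous of degree one in $(q,q')$. Hence the noise term in its differential is $-\sum_k\nabla(\sigma_k\sqrt{qq'})\circ\ud W^k$, which has zero integral over $\T^d$. With $\xi=\nabla\log(q/q')$, integration by parts gives
\[
\frac{\ud}{\ud r}\hel^2(q,q')=-2\frac{\ud}{\ud r}\int\sqrt{qq'}
=\frac12\int\sqrt{qq'}\,\bigl(\xi\cdot(\beta-\beta')-|\xi|^2\bigr)\le\frac18\int\sqrt{qq'}\,|\beta-\beta'|^2 .
\]
In general, approximate by means of \eqref{stab} along an almost surely convergent subsequence. The time integral and the initial distance converge, and $\hel$ is lower semicontinuous for weak convergence. The second inequality in \eqref{hel} follows from the Cauchy--Schwarz inequality.\qed

\subsubsection{Proof of Proposition \ref{p:closed}}
Uniqueness follows from \eqref{hel} and Gronwall's lemma, applied pathwise. For existence, let $m^0=\Phi^\beta_{t,\cdot}\mu$ and $m^{n+1}=\Phi_{t,\cdot}^{\beta+\mathsf b(\cdot,m^n)}\mu$. Put $\phi_n(r)=\sup_{\rho\in[t,r]}\hel^4(m_\rho^{n+1},m_\rho^n)\le4$. By \eqref{hel},
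\[
\phi_n(r)\le A_n\int_t^r\phi_{n-1},\qquad A_n=L^4\int_t^T\bigl(\|m_\rho^{n+1}\|_0+\|m_\rho^n\|_0\bigr)^2\ud\rho .
\]
The inequality of arithmetic and geometric means then gives
\[
\phi_n(T)\le4A_1\cdots A_n\frac{T^n}{n!}\le4\Bigl(\frac{eT}{n^2}\sum_{j=1}^nA_j\Bigr)^n .
\]
By \eqref{en}, $\sup_n\E_tA_n<\infty$. So $\sum_jA_j/j^2<\infty$ a.s., and $n^{-2}\sum_{j\le n}A_j\to0$ by Kronecker's lemma. Hence $(m^n)$ is a.s.\ Cauchy for $\hel$, uniformly in time.

It follows that $\mathsf b(\cdot,m^n)$ converges in $L^4$, $\ud r\,\ud\PP$-a.e., to a strategy $\mathsf b^\infty$. By \eqref{stab}, $m^n\to m:=\Phi_{t,\cdot}^{\beta+\mathsf b^\infty}\mu$, and then $\mathsf b^\infty=\mathsf b(\cdot,m)$. The last assertion of the proposition is inherited from the iterates.\qed

\section{From the MFG system to uniqueness and selection}\label{s:proofs}

In this section we prove the three theorems, taking Proposition \ref{p:grad} and Theorem \ref{th:apriori} for granted.

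\subsection{MFG system}
The first a priori estimate bounds the gradient independently of the Hamiltonian.

\begin{proposition}\label{p:grad}
Let $H\in C_c^\infty(\R^d)$. Let $g$ be $\cF_T$-measurable and $\psi$ be progressive, with $\|g\|_3\le A$ and $\|\psi\|_\infty\le A$ for a constant $A$. Suppose that $u=\cI[g,\psi-H(\nabla u)]$ on $[t,T]$. Then $\|\nabla u_t\|_\infty\le C_0A$, where $C_0$ depends only on $d,s,T$.
\end{proposition}

Set $R_0=C_0M$, and fix $H\in C_c^\infty(\R^d)$ with $H(p)=\frac12|p|^2$ for $|p|\le R_0$. The MFG system on $[t_0,T]$ is
\begin{equation}\label{system}
m=\Phi^{-\nabla u}_{t_0,\cdot}\mu,\qquad u=\cI\bigl[G(m_T),F(m)-H(\nabla u)\bigr].
\end{equation}
Any solution of the second equation satisfies $|\nabla u|\le R_0$. So $H(\nabla u)=\frac12|\nabla u|^2$ along solutions.

\begin{lemma}\label{l:verif}
Let $\alpha$ be a strategy and $m=\Phi^\alpha_{0,\cdot}\mu$. Then $(m,\alpha)$ is an equilibrium if and only if there is a process $u$ such that $(m,u)$ solves \eqref{system} with $t_0=0$ and $\alpha m=-m\nabla u$.
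\end{lemma}

\begin{proof}
Given $m$, the second equation of \eqref{system} has a unique solution. Indeed, by \eqref{S} with $(b,c)=(1,0)$, its right-hand side is a contraction for the norm $\sup_te^{-\lambda(T-t)}\operatorname{ess\,sup}\|u_t\|_1$ when $\lambda$ is large. For any strategy $\beta$, identity \eqref{dual} gives
\[
J(\beta;m)=\E(u_0,\mu)+\frac12\E\int_0^T\bigl(|\beta_t+\nabla u_t|^2,\Phi^\beta_{0,t}\mu\bigr)\ud t .
\]
Since $-\nabla u$ is a strategy, $\alpha$ is optimal exactly when $\alpha m=-m\nabla u$. In that case $m$ solves the first equation of \eqref{system}.
\end{proof}

\subsection{The main a priori estimate}
Apply \eqref{I}, and apply Proposition \ref{p:grad} with zero Hamiltonian. We find a constant $R$ such that, for arbitrary processes $m$ and $u$, the function $\cI_t[G(m_T),F(m)-H(\nabla u)]$ belongs to
\[
\mathcal B=\{\phi:\ \|\phi\|_{1+a}+\|\nabla\phi\|_\infty\le R\}.
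\]
For a frequency $K\ge1$, we introduce the norm
\[
\|\phi\|_*^2=\sum_k\langle k\rangle^{2+2a}\min(\langle k\rangle,K)^{2a}\,|\hat\phi(k)|^2 .
\]
It is the $H^{s+1}$ norm below the frequency $K$, and $K^a$ times the $H^{1+a}$ norm above it. In particular,
\begin{equation}\label{star}
\|\phi\|_{1+a}\le\|\phi\|_*\le\min\bigl(\|\phi\|_{s+1},K^a\|\phi\|_{1+a}\bigr).
\end{equation}
Given also $\Lambda,\lambda\ge1$, put $\ell=\Lambda K^a$. Let $\mathcal X$ be the set of Borel maps $U:[0,T]\times\cP\to\mathcal B$ such that
\[
\|U(t,\mu)-U(t,\mu')\|_*\le\ell e^{\lambda(T-t)}\hel(\mu,\mu').
\]
It is complete for the distance $\sup_{t,\mu}e^{-\lambda(T-t)}\|U(t,\mu)-U'(t,\mu)\|_*$. For $U\in\mathcal X$, with $m$ solving \eqref{closed}, define
\[
\mathcal TU(t,\mu)=\cI_t\bigl[G(m_T),F(m)-H(\nabla U(\cdot,m))\bigr]\in\mathcal B .
\]
By Proposition \ref{p:closed} and the iteration in its proof, $\mathcal TU$ is deterministic, Borel, and independent of the setup.

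\begin{theorem}\label{th:apriori}
For each $\varepsilon\in(0,1]$, one can choose $\Lambda$, $\lambda$ and $K\le N_0(\varepsilon)$ so that the following holds for all $N\ge K$ and all $U\in\mathcal X$. On any setup, let $u$ be a progressive $\mathcal B$-valued process on $[t,T]$, and let $\mu,\mu'\in\cP$ be $\cF_t$-measurable. Put $m=\Phi^{-\nabla u}_{t,\cdot}\mu$. Suppose that, for a constant $\delta\ge0$,
\[
\|u_r-U(r,m_r)\|_*\le\delta e^{\lambda(T-r)}\qquad \ud r\,\ud\PP\text{-a.e.}
\]
Then
\begin{equation}\label{key}
\bigl\|\cI_t[G(m_T),F(m)-H(\nabla u)]-\mathcal TU(t,\mu')\bigr\|_*\le\tfrac12e^{\lambda(T-t)}\bigl(\delta+\ell\,\hel(\mu,\mu')\bigr).
\end{equation}
\end{theorem}

\subsection{Proof of Theorems \ref{th:mfg} and \ref{th:master}}
\emph{First Step.} Apply \eqref{key} with $m$ solving \eqref{closed}, $u=U(\cdot,m)$ and $\delta=0$. This shows that $\mathcal T$ maps $\mathcal X$ into itself. Next let $m$ solve \eqref{closed} for another $U'\in\mathcal X$. Apply \eqref{key} with $u=U'(\cdot,m)$, $\mu'=\mu$, and $\delta$ equal to the distance between $U$ and $U'$. This shows that $\mathcal T$ is a contraction. Let $U$ be its fixed point.

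\emph{Second Step.} Let $m$ solve \eqref{closed} from $(t_0,\mu)$, and let $u=U(\cdot,m)$. For each $t\ge t_0$, apply \eqref{key} with $\delta=0$ and both initial densities equal to $m_t$. We obtain
\[
\cI_t[G(m_T),F(m)-H(\nabla u)]=U(t,m_t)=u_t .
\]
So $(m,u)$ solves \eqref{system}. In particular $|\nabla U|\le R_0$, and $U$ is a Lipschitz solution of the master equation.

\emph{Third Step.} Let $(m,u)$ be any solution of \eqref{system}, on any setup. Then $u$ is $\mathcal B$-valued, so
\[
\delta=\sup_{r\ge t_0}e^{-\lambda(T-r)}\operatorname{ess\,sup}\|u_r-U(r,m_r)\|_*
\]
is finite. Applying \eqref{key} at each time $t$, with both initial densities equal to $m_t$, gives $\delta\le\delta/2$. Hence $u=U(\cdot,m)$, and $m$ is the solution of \eqref{closed}. Together with Lemma \ref{l:verif} and Proposition \ref{p:closed}, this proves Theorem \ref{th:mfg}.

Finally, let $\tilde U$ be another Lipschitz solution, with flow $m$ from $(t_0,\mu)$. By Proposition \ref{p:closed}, the process $u=\tilde U(\cdot,m)$ satisfies $u=\cI[G(m_T),F(m)-\frac12|\nabla u|^2]$. Its gradient is bounded, so Proposition \ref{p:grad} applies with a suitable cutoff of $\frac12|p|^2$ and gives $|\nabla u|\le R_0$. Thus $(m,u)$ solves \eqref{system}, and $\tilde U(t_0,\mu)=U(t_0,\mu)$.\qed

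\subsection{Proof of Theorem \ref{th:select}}
Write $\mathcal L(q,\beta)=\mathsf F(q)+\frac12(|\beta|^2,q)$. For a strategy $\beta$, set
\[
\mathcal J^\varepsilon(\beta)=\E\Bigl[\mathsf G(q_T)+\int_0^T\mathcal L(q_r,\beta_r)\ud r\Bigr],\qquad q=\Phi^\beta_{0,\cdot}\mu .
\]
Let $V(t,\mu)$ be the same cost over $[t,T]$ along the flow \eqref{closed}. We first show that $U$ is the derivative of $V$, and then that the equilibrium minimizes $\mathcal J^\varepsilon$. In these two steps, constants may depend on $\varepsilon$.

Let $m$ solve \eqref{closed} from $(t,\mu)$, let $u=U(\cdot,m)$, and let $q=\Phi^\beta_{t,\cdot}\mu'$. Subtracting the identities \eqref{dual} for $q$ and for $m$ gives
\begin{equation}\label{compare}
\begin{split}
&\E_t\Bigl[(u_r,q_r-m_r)+\int_t^r\bigl(\mathcal L(q_\rho,\beta_\rho)-\mathcal L(m_\rho,-\nabla u_\rho)\bigr)\ud\rho\Bigr]\\
&\qquad=(u_t,\mu'-\mu)+\E_t\int_t^r\Bigl(\tfrac12(|\beta_\rho+\nabla u_\rho|^2,q_\rho)+\mathcal E_\rho\Bigr)\ud\rho ,
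\end{split}
\end{equation}
where $\mathcal E=\mathsf F(q)-\mathsf F(m)-(F(m),q-m)$. Put $\hel_\rho=\hel(q_\rho,m_\rho)$. By \eqref{pot} and \eqref{A}, $|\mathcal E_\rho|\le M\hel_\rho\|q_\rho-m_\rho\|_0$. The analogous remainder for $\mathsf G$ is at most $C\hel_T^2$ in absolute value.

\emph{First Step.} Let $q$ solve \eqref{closed} from $(t,\mu')$, so that $\|\beta_\rho+\nabla u_\rho\|_{L^4}\le C\hel_\rho$. By \eqref{hel},
\[
\hel_\rho^2\le\hel_t^2e^{CI},\qquad I=\int_t^T(\|q_r\|_0+\|m_r\|_0)\ud r .
\]
By \eqref{L2} and Khasminskii's lemma on short subintervals, all exponential moments of $I$ are bounded uniformly in $\mu$ and $\mu'$. Thus \eqref{compare} with $r=T$ gives
\[
|V(t,\mu')-V(t,\mu)-(U(t,\mu),\mu'-\mu)|\le C\hel_t\Bigl(\hel_t+\Bigl(\E\int_t^T\|q_r-m_r\|_0^2\ud r\Bigr)^{1/2}\Bigr).
\]
By \eqref{stab}, the right-hand side is $o(\hel(\mu,\mu'))$ as $\mu'\to\mu$ in $L^2$.

Along a segment $\mu_\eta=\mu_0+\eta(\mu_1-\mu_0)$, we have $\hel^2(\mu_\eta,\mu_{\eta'})\le2|\eta-\eta'|^2/\min(\eta,1-\eta)$. So $\eta\mapsto V(t,\mu_\eta)$ is continuous on $[0,1]$ and has derivative $(U(t,\mu_\eta),\mu_1-\mu_0)$ on $(0,1)$. Since $U$ is Lipschitz,
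\begin{equation}\label{C11}
|V(t,\mu_1)-V(t,\mu_0)-(U(t,\mu_0),\mu_1-\mu_0)|\le C\hel(\mu_0,\mu_1)\|\mu_1-\mu_0\|_{-1}.
\end{equation}

\emph{Second Step.} Let $\beta$ be any strategy and $q=\Phi^\beta_{0,\cdot}\mu$. Constants may now also depend on $\beta$ and $\mu$. On an interval $[t,r]$ of length $\tau$, let $m$ solve \eqref{closed} from $(t,q_t)$. Put $\omega=\E\int_t^r\|q_\rho\|_0^2\ud\rho$.

The first inequality in \eqref{hel} gives $\hel_\rho\le C\sqrt\tau$ on $[t,r]$. By \eqref{stab}, $\E\int_t^r\|q_\rho-m_\rho\|_0^2\ud\rho\le C\omega$. Then \eqref{duhamel} and Lemma \ref{l:smooth} give $\E\|q_r-m_r\|_{-1}\le C\sqrt{\tau\omega}$. By the flow property,
\[
V(t,q_t)=\E_t\Bigl[V(r,m_r)+\int_t^r\mathcal L(m_\rho,-\nabla u_\rho)\ud\rho\Bigr].
\]
Combining these facts with \eqref{compare} and \eqref{C11}, we find
\[
\E\Bigl[V(r,q_r)+\int_t^r\mathcal L(q_\rho,\beta_\rho)\ud\rho\Bigr]\ge\E V(t,q_t)-C\tau\sqrt\omega .
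\]
Sum over a uniform partition of $[0,T]$. By the Cauchy--Schwarz inequality and \eqref{en}, the total error is $O(\sqrt\tau)$. Therefore $\mathcal J^\varepsilon(\beta)\ge V(0,\mu)=\mathcal J^\varepsilon(\alpha^\varepsilon)$.

\emph{Third Step.} Let $q^0[\beta]$ be the noiseless flow in \eqref{energy}, computed pathwise when $\beta$ is random. The function $\mathsf F$ is Lipschitz for the $L^2$ norm, and $\mathsf G$ is Lipschitz for the $H^{-1}$ norm. So \eqref{stab} with $\kappa'=0$ gives
\begin{equation}\label{close}
\E\int_0^T\|\Phi^\beta_{0,r}\mu-q^0_r[\beta]\|_0^2\ud r\le C\varepsilon^2,\qquad
|\mathcal J^\varepsilon(\beta)-\E\mathcal J^0(\beta)|\le C\varepsilon .
\end{equation}
Here $C$ depends on $\|\beta\|_\infty$ and $\mu$, but not on $\varepsilon$ or $N$. Since $|\alpha^\varepsilon|\le R_0$, the second step yields
\[
\E\mathcal J^0(\alpha^\varepsilon)\le\mathcal J^0(\beta)+C\varepsilon
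\]
for every bounded deterministic $\beta$. Letting $\varepsilon\to0$ shows that the infimum of $\mathcal J^0$ is unchanged by the constraint $|\beta|\le R_0$. Minimizing under this constraint gives the stated bound on the energy.

By the Aubin--Lions lemma, the set of pairs $(q^0[\beta],\beta q^0[\beta])$ with $|\beta|\le R_0$ is compact. The topology is the strong one of $L^2((0,T)\times\T^d)\cap C([0,T];H^{-1})$ for the first component, and the weak one of $L^2$ for the second. The energy is lower semicontinuous on this set, because $(q,j)\mapsto|j|^2/q$ is convex. Hence a minimizer exists, and flows of nearly minimal energy are close to $\mathcal M$. By Markov's inequality, the distance from $q^0[\alpha^\varepsilon]$ to $\mathcal M$ tends to $0$ in probability. By \eqref{close}, the same holds for $m^\varepsilon$.\qed

\section{Proof of the a priori estimates}\label{s:apriori}

Fix an even function $\chi\in C_c^\infty(\R^d;[0,1])$ that is supported in the unit ball and equals $1$ on the ball of radius $1/2$. Let $P_K$ be the Fourier multiplier with symbol $\chi(k/K)$, and let $Q_K=1-P_K$. Both operators are bounded on $L^\infty$, uniformly in $K$. Moreover,
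\begin{equation}\label{PQ}
\|\nabla P_K\phi\|_s\le C\|\phi\|_*,\qquad \|\nabla Q_K\phi\|_b\le CK^{b-s}\|\phi\|_*\quad(0\le b\le a).
\end{equation}

\subsection{A change of measure gains one derivative}
Let $\theta=(\theta^k)_{|k|\le K}$ be a bounded progressive process on $[t,T]$. For $\eta\in[0,1]$, let $W^{(\eta)}=W+\eta\int_t^\cdot\theta_\rho\ud\rho$, and let $\PP^\eta$ be the Girsanov measure under which $W^{(\eta)}$ is a family of Brownian motions. Denote by $\E^\eta$, $S^\eta$ and $\cI^\eta$ the objects attached to this new setup.

\begin{lemma}\label{l:girs}
Assume that, for an $\cF_t$-measurable $\Theta$ and some $\lambda\ge1$,
\[
\bigl(\E^\eta_t|\theta_\rho|^4\bigr)^{1/4}\le\Theta e^{-\lambda(\rho-t)}\qquad\text{for all $\eta\in[0,1]$ and a.e.\ $\rho$.}
\]
Let $c\in\{0,s+1\}$, and let $\psi$ be $\cF_r$-measurable with $\|\psi\|_c\le1$. Then
\[
\|(S^1_{t,r}-S^0_{t,r})\psi\|_{s+1}\le C\,\Theta\,(r-t)^{-(s+1-c)/2}\min(r-t,\lambda^{-1})^{1/2}.
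\]
The constant $C$ depends neither on $K$ nor on the bound of $\theta$.
\end{lemma}

\begin{proof}
It suffices to prove the estimate when $|\theta|\le1$, using the hypothesis for $\eta=0$ only. Indeed, for large $n$ that case applies to the passage from $\PP^{j/n}$ to $\PP^{(j+1)/n}$, with $\theta/n$ and $\Theta/n$. We then sum over $j$.

Let $Z$ be the density process of $\PP^1$ with respect to $\PP=\PP^0$, so that $Z_t=1$. As $|\theta|\le1$, we have $\E_tZ_\rho^4\le C$, and hence
\begin{equation}\label{Z}
\bigl(\E_tZ_\rho^2|\theta_\rho|^2\bigr)^{1/2}\le C\Theta e^{-\lambda(\rho-t)}.
\end{equation}
Take a smooth $h$ with $\|h\|_{-s-1}\le1$, and put $h_\rho=\Phi_{t,\rho}h$. Put also $v=\sum_k\sigma_k\theta^k$, so that $\|v\|_s\le|\theta|$. The process $h_\rho$ solves \eqref{FP} with noise $W^{(1)}$ and drift $-v$. Applying \eqref{duhamel} under $\PP^1$ gives
\begin{equation}\label{two}
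\bigl((S^1_{t,r}-S^0_{t,r})\psi,h\bigr)=\E_t\bigl[(Z_r-1)(\psi,h_r)\bigr]-\int_t^r\E_t\bigl[Z_\rho\bigl(S^1_{\rho,r}\psi,\dv(v_\rho h_\rho)\bigr)\bigr]\ud\rho .
\end{equation}

By It\^o's isometry and \eqref{Z}, $\E_t(Z_r-1)^2\le C\Theta^2\min(r-t,\lambda^{-1})$. By Lemma \ref{l:smooth}, $\E_t\|h_r\|_{-c}^2\le C(r-t)^{-(s+1-c)}$. So the first term of \eqref{two} obeys the required bound.

For the second term, let $b\in\{0,s\}$ with $c\le b+1$. By \eqref{S} under $\PP^1$,
\[
\bigl|\bigl(S^1_{\rho,r}\psi,\dv(v_\rho h_\rho)\bigr)\bigr|\le C(r-\rho)^{-(b+1-c)/2}|\theta_\rho|\,\|h_\rho\|_{-b}.
\]
By \eqref{Z} and Lemma \ref{l:smooth} under $\PP$, the integrand in \eqref{two} is therefore at most
\[
C\Theta e^{-\lambda(\rho-t)}(r-\rho)^{-(b+1-c)/2}(\rho-t)^{-(s+1-b)/2}
\]
in absolute value. If $c=s+1$, take $b=s$. If $c=0$, take $b=s$ on the first half of $[t,r]$ and $b=0$ on the second half. In both cases the integral is at most
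\[
C\Theta(r-t)^{-(s+1-c)/2}\int_t^re^{-\lambda(\rho-t)}\bigl[(\rho-t)^{-1/2}+(r-\rho)^{-1/2}\bigr]\ud\rho .
\]
The last integral is at most $C\min(r-t,\lambda^{-1})^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:apriori}}
All constants in this proof are independent of $\Lambda,\lambda,K,\varepsilon$ and $N$.

\emph{First Step: the coupling.} By Proposition \ref{p:closed}, there is a process $m'$ that starts from $\mu'$ at time $t$ and solves \eqref{FP} with drift
\[
-\nabla P_Ku_r-\nabla Q_KU(r,m'_r).
\]
Put $u'=U(\cdot,m')$, $D=u-u'$ and $v=-\nabla P_KD$. The drift of $m'$ has the two expressions
\begin{equation}\label{drift}
-\nabla u+\nabla Q_KD=-\nabla u'+v .
\end{equation}
Since $K\le N$, we can write $v=\sum_{|k|\le K}\sigma_k\theta^k$ with $\theta$ bounded. By \eqref{PQ},
\begin{equation}\label{theta}
|\theta|=\varepsilon^{-1}\|v\|_s\le C\varepsilon^{-1}\|D\|_* .
\end{equation}
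By the second expression in \eqref{drift}, $m'$ solves \eqref{closed} with noise $W^{(1)}$. By Proposition \ref{p:closed},
\begin{equation}\label{rep}
\mathcal TU(t,\mu')=\cI^1_t[G(m'_T),\psi'],\qquad\psi'=F(m')-H(\nabla u').
\end{equation}

\emph{Second Step: the two populations stay close.} With respect to $W^{(\eta)}$, the drifts of $m$ and $m'$ are $-\nabla u-\eta v$ and $-\nabla u'+(1-\eta)v$. They are bounded by $CR$. Let $I_r=\int_t^r(\|m_\rho\|_0+\|m'_\rho\|_0)\ud\rho$. By \eqref{L2}, there is a constant $C_1$ such that $\E^\eta_\rho[I_T-I_\rho]\le C_1$ for all $\rho$ and $\eta$. By Khasminskii's lemma,
\begin{equation}\label{khas}
\E_t^\eta\exp\bigl(I_T/(2C_1)\bigr)\le2 .
\end{equation}

Write $\hel_r=\hel(m_r,m'_r)$. The hypothesis on $u$ and the definition of $\mathcal X$ give
\[
\|D_r\|_*\le e^{\lambda(T-r)}(\delta+\ell\hel_r).
\]
By the first expression in \eqref{drift}, the drifts of $m$ and $m'$ differ by $\nabla Q_KD$. By \eqref{PQ}, this field has $L^4$ norm at most $CK^{3/4-s}\|D\|_*$. Let $Y_r=\delta^2+\ell^2\hel_r^2$. Since $\ell^2=\Lambda^2K^s$, inequality \eqref{hel} gives
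\[
Y_r\le Y_t+C_2\Lambda^2K^{3/2-s}e^{2\lambda T}\int_t^rY_\rho\,\ud I_\rho .
\]
We impose the condition
\begin{equation}\label{K}
C_2\Lambda^2K^{3/2-s}e^{2\lambda T}\le\frac1{4C_1}.
\end{equation}
Then Gronwall's lemma and \eqref{khas} give $\E_t^\eta Y_r^2\le2Y_t^2$. With
\[
\Theta=2e^{\lambda(T-t)}\bigl(\delta+\ell\,\hel(\mu,\mu')\bigr),
\]
we obtain, for all $\eta\in[0,1]$,
\begin{equation}\label{mom}
\bigl(\E_t^\eta\|D_r\|_*^4\bigr)^{1/4}\le\Theta e^{-\lambda(r-t)},\qquad
\bigl(\E_t\hel_r^2\bigr)^{1/2}\le\Theta/\ell .
\end{equation}

\emph{Third Step: comparison of the values.} By \eqref{rep}, the difference in \eqref{key} equals $A_1-A_2+A_3$, where
\begin{align*}
A_1&=\cI_t\bigl[G(m_T)-G(m'_T),F(m)-F(m')\bigr],\\
A_2&=\cI_t\bigl[0,H(\nabla u)-H(\nabla u')\bigr],\\
A_3&=(\cI_t^0-\cI_t^1)\bigl[G(m'_T),\psi'\bigr].
\end{align*}
By \eqref{star}, \eqref{I}, \eqref{A} and \eqref{mom},
\[
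\|A_1\|_*\le K^a\|A_1\|_{1+a}\le CK^a\Theta/\ell=C\Theta/\Lambda .
\]

For $A_2$, write $H(\nabla u)-H(\nabla u')=\Gamma\cdot\nabla D$, with $\Gamma=\int_0^1\nabla H(\nabla u'+\eta\nabla D)\ud\eta$. The map $\nabla H$ is bounded and Lipschitz, $a<1$, and $u,u'$ are $\mathcal B$-valued. Hence $\|\Gamma\|_\infty+\|\Gamma\|_a\le C$. By \eqref{PQ},
\[
\|\Gamma\cdot\nabla P_KD\|_a\le C\|D\|_*,\qquad\|\Gamma\cdot\nabla Q_KD\|_0\le CK^{-s}\|D\|_* .
\]
Apply \eqref{S} with $(b,c)=(s+1,a)$ to the first product, and with $(b,c)=(1+a,0)$ to the second. In both cases $b-c=1+a$. Using the two upper bounds in \eqref{star}, and then \eqref{mom}, we get
\[
\|A_2\|_*\le C\Theta\int_t^T(r-t)^{-(1+a)/2}e^{-\lambda(r-t)}\ud r\le C\Theta\lambda^{-(1-a)/2}.
\]

For $A_3$, note that $\|G(m_T')\|_{s+1}+\|\psi'\|_0\le C$. By \eqref{theta} and \eqref{mom}, Lemma \ref{l:girs} applies with $C\Theta/\varepsilon$ in place of $\Theta$. It gives
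\[
\|A_3\|_*\le\|A_3\|_{s+1}\le\frac{C\Theta}\varepsilon\Bigl(\lambda^{-1/2}+\int_0^T\rho^{-(s+1)/2}\min(\rho,\lambda^{-1})^{1/2}\ud\rho\Bigr)\le\frac{C\Theta}\varepsilon\lambda^{-(2-s)/2}.
\]
The integral converges at $0$ precisely because $s<2$.

\emph{Conclusion.} Under \eqref{K}, the left-hand side of \eqref{key} is at most
\[
C_3\Theta\bigl(\Lambda^{-1}+\lambda^{-(1-a)/2}+\varepsilon^{-1}\lambda^{-(2-s)/2}\bigr),
\]
where we may take $C_3\ge1$. The factor multiplying $\Theta$ does not involve $K$. Choose $\Lambda=12C_3$ and $\lambda=C_4\varepsilon^{-2/(2-s)}$, with $C_4$ large. The bound is then at most $\Theta/4$, which is \eqref{key}. Finally, choose $K$ so that \eqref{K} holds. Since $s>3/2$, this is possible with $K\le\exp(C\varepsilon^{-2/(2-s)})$.\qed

\subsection{Proof of Proposition \ref{p:grad}}
By \eqref{I}, $u$ is bounded in $H^{1+a}$. Fix a smooth $\mu\in\cP$ and $z\in\R^d\setminus\{0\}$. It suffices to show that, almost surely,
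\begin{equation}\label{goal}
\bigl|\bigl(u_t,\mu-\mu(\cdot-z)\bigr)\bigr|\le C_0A|z| .
\end{equation}
Indeed, we can then let $\mu$ and $z$ range over countable dense sets.

\emph{First Step: coupling by reflection.} For an integer $n$, let $u^n=P_nu$ and
\[
\mathsf b_r(x,y)=-\int_0^1\nabla H\bigl(\eta\nabla u^n_r(x)+(1-\eta)\nabla u^n_r(y)\bigr)\ud\eta .
\]
This field is Lipschitz in $(x,y)$ and bounded by $\|\nabla H\|_\infty$. It satisfies
\begin{equation}\label{cancel}
H(\nabla u^n(x))-H(\nabla u^n(y))+\mathsf b(x,y)\cdot\bigl(\nabla u^n(x)-\nabla u^n(y)\bigr)=0 .
\end{equation}
Take the product of the setup with a space that carries a Brownian motion $B$ and an independent point $X_t$ of law $\mu$. Let $Y_t=X_t+z$. In $\R^d$, solve
\begin{align*}
\ud X_r&=\mathsf b_r(X_r,Y_r)\ud r+\sqrt2\,\ud B_r+\sum_{|k|\le n}\sigma_k(X_r)\ud W^k_r,\\
\ud Y_r&=\mathsf b_r(X_r,Y_r)\ud r+\sqrt2\,(\mathrm{Id}-2\mathsf e_r\otimes\mathsf e_r)\ud B_r+\sum_{|k|\le n}\sigma_k(Y_r)\ud W^k_r,
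\end{align*}
where $\mathsf e=(X-Y)/|X-Y|$, up to the meeting time $\tau$. After $\tau$, let $Y=X$. The coefficients are bounded, and locally Lipschitz off the diagonal, so the solution exists.

Integrating out the auxiliary space in It\^o's formula shows that the conditional law of $X_r$ on $\T^d$ solves \eqref{FP}. The noise is truncated at $n$. The drift is the conditional mean of $\mathsf b_r(X_r,Y_r)$ given $X_r$, and it is bounded by $\|\nabla H\|_\infty$. This law belongs to our class of solutions. Indeed, remove the drift by a Girsanov transformation of $B$. The Cauchy--Schwarz inequality then bounds the $L^2$ norm of the law by a constant times $\|q^\circ_r\|_\infty^{1/2}$, where $q^\circ$ is the regular driftless solution. The same remarks apply to $Y$.

Apply \eqref{dual} with these two drifts. By \eqref{stab}, truncating the noise produces an error that vanishes as $n\to\infty$. By \eqref{en}, so does replacing $\nabla u$ by $\nabla u^n$. Subtract the two identities and use \eqref{cancel}. We get
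\begin{equation}\label{diff}
\bigl(u_t,\mu-\mu(\cdot-z)\bigr)=\E_t\Bigl[g(X_T)-g(Y_T)+\int_t^{\tau\wedge T}\bigl(\psi_r(X_r)-\psi_r(Y_r)\bigr)\ud r\Bigr]+o(1).
\end{equation}

\emph{Second Step: the meeting time.} Before $\tau$, the process $X-Y$ is a martingale with covariance rate $8\,\mathsf e\otimes\mathsf e+\varsigma\,\mathrm{Id}$, where
\[
\varsigma=\sum_{|k|\le n}\bigl(\sigma_k(X)-\sigma_k(Y)\bigr)^2\le C_5|X-Y|^\zeta,\qquad\zeta=s-\tfrac32,\quad C_5=C_5(d,s).
\]
Let $\Psi(\varrho)=C_5\varrho^\zeta/(4\zeta)$, and define $\phi$ by
\[
\phi(0)=0,\qquad\phi'(\varrho)=\frac14\int_{\varrho\wedge1}^1e^{\Psi(y)-\Psi(\varrho)}\ud y .
\]
This function is $C^1$, concave, nondecreasing, and constant on $[1,\infty)$. It satisfies $\phi(1)(\varrho\wedge1)\le\phi(\varrho)\le\phi'(0)\varrho$. Where $\varrho=|X-Y|\in(0,1)$, the drift of $\phi(|X-Y|)$ is
\[
\Bigl(4+\frac\varsigma2\Bigr)\phi''+\frac{(d-1)\varsigma}{2\varrho}\phi'\le4\phi''+C_5\varrho^{\zeta-1}\phi'=-1 .
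\]
By It\^o's formula,
\[
\E_t\,\phi(|X_r-Y_r|)+\E_t\int_t^{r\wedge\tau}\mathbf 1_{\{|X_\rho-Y_\rho|<1\}}\ud\rho\le\phi'(0)|z| .
\]
It follows that $\E_t[|X_r-Y_r|\wedge1]\le C|z|$ for all $r$, and then that $\E_t[\tau\wedge T-t]\le C|z|$. Here $C$ depends only on $d,s,T$. Insert these bounds in \eqref{diff}, use $H^3\subset W^{1,\infty}$, and let $n\to\infty$. This proves \eqref{goal}.\qed

\end{document}
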